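\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{corollary}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[subsubsection]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Emb}{\operatorname{Emb}}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\rF}{\mathrm{F}}
\newcommand{\tG}{\widetilde G}
\newcommand{\ttau}{\widetilde\tau}

\begin{document}

\title{Finiteness properties of piecewise integral linear groups}
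\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $n\ge 2$, let $V_n$ be the group of bijections of $\RR^n$, taken up to null sets, that cut $\RR^n$ into finitely many rational polyhedral cones and move each cone by a matrix in $\GL_n(\ZZ)$. We prove that $V_n$ is a finitely presented simple group, and that it is even of type $\rF_\infty$. The same holds with $\SL_n(\ZZ)$ in place of $\GL_n(\ZZ)$, where the case $n=2$ is Thompson's group $V$. It follows that the action on measured laminations embeds the mapping class group of a closed surface of genus $g\ge 3$ into a simple group of type $\rF_\infty$, namely $V_{6g-6}$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
Thurston observed that Thompson's groups $F$ and $T$ are the groups of homeomorphisms of an interval and of a circle that are piecewise in $\mathrm{PSL}_2(\ZZ)$, and he defined piecewise integral projective maps in all dimensions, see \cite[\S7]{CFP}. Such maps are common. For example, mapping classes act in this way on the boundary of Teichm\"uller space. In dimension one, the groups $F$ and $T$ and their discontinuous relative $V$ are of type $\rF_\infty$, see \cite{Br87}. In higher dimensions much less is understood, and Thurston is credited with asking whether the analogue of $T$ is even finitely generated. This paper is about the higher-dimensional analogues $V_n$ of $V$. Two lines of earlier work bear on them.

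First, $V_n$ is a topological full group, and also a scissors automorphism group. General theorems of Matui \cite{Mat} and Nekrashevych \cite{Nek} show that its commutator subgroup is simple and finitely generated. Its homology with constant coefficients is accessible by the methods of Li \cite{Li} and of Kupers, Lemann, Malkiewich, Miller and Sroka \cite{KLMMS}. These results do not decide whether it is finitely presented.

Second, higher finiteness properties of Thompson-like groups are usually proved by the method of Brown, Stein and Farley \cite{Br87,Ste,Far}. It needs finitely many types of subdivisions, such that any two iterated subdivisions have a common iterated subdivision. For $V_n$ the natural candidate is the bisection of a unimodular cone, and the condition becomes a cone-by-cone form of Oda's strong factorization conjecture. That conjecture was recently proved for $n=3$ by Tschinkel and Zhang \cite{TZ}, and it is open for $n\ge 4$. Its weighted version holds in all dimensions by Adiprasito and Pak \cite{AP}, but it uses infinitely many types of subdivisions.

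So one is left with two questions. Is $V_n$ finitely presented? Is it of type $\rF_\infty$? To our knowledge, neither had been answered for any $n\ge 3$. The first one is also relevant to the Boone--Higman problem of embedding groups into finitely presented simple groups. Belk, Fournier-Facio, Hyde and Zaremsky \cite{BFHZ} found such embeddings for $\Aut(F_r)$ and for mapping class groups of non-closed surfaces, and left aside closed surfaces of genus at least three. We recall the first question, and the idea of applying it to closed surfaces, from lectures of Belk, and we claim neither as our own.

We show that both questions have a positive answer for every $n$.

\subsection{Statement of main results}

\subsubsection{The groups}
Fix $n\ge 2$, and let $\Gamma$ be either $\GL_n(\ZZ)$ or $\SL_n(\ZZ)$. Consider the maps $\RR^n\to\RR^n$ that are bijective up to null sets and agree with an element of $\Gamma$ on each member of a finite dissection of $\RR^n$ into rational polyhedral cones. Identifying maps that agree almost everywhere, we obtain a group $V(\Gamma)$. We set $V_n=V(\GL_n(\ZZ))$. The group $V(\SL_2(\ZZ))$ is Thompson's group $V$.

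Recall that a group is {\em of type $\rF_\infty$} if it has a classifying space with finitely many cells in each dimension. Equivalently, it is finitely presented and {\em of type $\FP_\infty$}, meaning that the trivial module $\ZZ$ has a resolution by finitely generated free modules.

\begin{theorem}\label{mainth}
For every $n\ge 2$, the groups $V(\GL_n(\ZZ))$ and $V(\SL_n(\ZZ))$ are simple and of type $\rF_\infty$. In particular, they are finitely presented.
\end{theorem}

This is the combination of Proposition~\ref{simpleprop} and Theorems~\ref{FPth} and~\ref{fpth}.

\subsubsection{Embeddings}
Many groups sit inside $V_n$ for geometric reasons. The following examples are checked in \S\ref{embsec}.

\begin{corollary}\label{embcor}
(i) The group of piecewise integral projective homeomorphisms of $S^{n-1}$ is a subgroup of the simple group $V_n$ of type $\rF_\infty$.

(ii) For $g\ge 3$, the action on measured laminations embeds the mapping class group of the closed orientable surface of genus $g$ into the simple group $V_{6g-6}$ of type $\rF_\infty$.
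\end{corollary}

\begin{remark}
Let us say what is not claimed.

(i) We do not answer Thurston's question on the subgroup of continuous elements of $V_n$, and we prove no new case of Oda's conjecture. Our proof does not produce an explicit presentation.

(ii) The mere existence of an embedding in Corollary~\ref{embcor}(ii) is an instance of the Boone--Higman conjecture, and any general solution of that conjecture implies it. The content of the corollary is that the natural geometric target already works.
\end{remark}

\subsection{Methods}

\subsubsection{Linearization}
We do not construct common subdivisions. Instead, we resolve $\ZZ$ by a complex spanned by dissections with labelled pieces, and kill its homology one degree at a time by adding new labels. This is Tate's construction \cite{Tate}, in a category where multiplication is disjoint union. It is close in spirit to the cellular algebras of \cite{GKR}.

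The number of labels needed in each degree is governed by the linear part of the complex. This imitates the principle that finiteness of an algebra is detected by its cotangent complex, see \cite[\S7.4.3]{Lur}. We show that the linear part resolves the module $C$ of piecewise constant functions on a cone. Functions, unlike dissections, can be subtracted, and this is what frees us from strong factorization.

\subsubsection{Diophantine approximation}
The geometric part of the proof is that $C$ is of type $\FP_\infty$ over the monoid ring of self-embeddings of a cone. The module $C$ is resolved by a complex of tuples of lattice vectors, of the kind used for Steinberg modules and polytope groups in \cite{LS,Dup}. We have to replace arbitrary tuples by tuples from finitely many $\Gamma$-orbits {\em without leaving the cone they span}.

For this we take the short vectors of a quadratic form that nearly degenerates along a given ray. Such forms go back to Hermite, see \cite{Lag}, and cofinite complexes of short vectors are standard in reduction theory, see \cite{Ash}. What we use is that a lattice vector very close to a ray cannot lie strictly on the other side of a given rational hyperplane.

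\subsubsection{Centrality}
Finite presentability needs a separate non-abelian argument. We show that finitely many relations make all the other relations central, in the manner of the theorem on $K_2$ and the Steinberg group \cite[\S5]{Mil}. Finite generation of $H_2$ then finishes the proof.

\subsection{Conventions}\label{convsec}
All cones are rational polyhedral. A cone is {\em solid} if it has dimension $n$, and {\em pointed} if it contains no line. We write $\sigma=\RR^n_{\ge 0}$, and denote by $W\subset\Gamma$ the stabilizer of $\sigma$. It consists of all permutation matrices, or of the even ones.

Complexes are homologically graded and bounded below. A complex of modules over a ring is {\em of finite type} if it is quasi-isomorphic to a complex of finitely generated free modules. We use the following standard facts, see \cite[Tag 064N]{Stacks}, whose proofs do not need commutativity, and \cite[VIII.4]{Br82}.
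\begin{itemize}
\item[(F1)] Complexes of finite type are closed under extensions and under retracts in the derived category.
\item[(F2)] A complex $E$ is of finite type if for each $N$ it has a subcomplex $E'$ of finite type with $H_i(E/E')=0$ for $i\le N$.
\item[(F3)] If a module $M$ is of finite type and $Q_k\to\dots\to Q_0\to M\to 0$ is exact with all $Q_i$ finitely generated and free, then the kernel of the first map is finitely generated.
\end{itemize}

\section{Regions and markings}

\subsection{Regions}

\subsubsection{The definition}
A {\em region} is a finite union of subsets $U\times\{j\}$ of $\RR^n\times\NN$ with $U$ a solid cone. We identify $\RR^n$ with $\RR^n\times\{0\}$. Null sets are ignored throughout, so regions are closed under finite unions, intersections and differences.

A map on a region is {\em linear} if the region lies in one sheet $\RR^n\times\{i\}$ and the map has the form $(y,i)\mapsto(\gamma y,j)$ with $\gamma\in\Gamma$. An {\em embedding} $Y\to Y'$ is an injective map which is linear on each part of a finite partition of $Y$ into regions. The set of embeddings is denoted $\Emb(Y,Y')$, and the surjective ones are the isomorphisms. Thus $V(\Gamma)=\Aut(\RR^n)$. If $Y'\subseteq Y$, we view $\Aut(Y')$ as a subgroup of $\Aut(Y)$ by extending by the identity.

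\subsubsection{Tiles}
A {\em tile} is a region $\gamma\sigma\times\{j\}$ with $\gamma\in\Gamma$. A {\em bisection} of the tile with generators $u_1,\dots,u_n$ divides it into the two tiles obtained by substituting $u_i+u_k$ for $u_i$ or for $u_k$, where $i\neq k$. Let $b_0,b_1\in\SL_n(\ZZ)$ be the elementary matrices with
$$b_0\sigma=\sigma\cap\{x_1\ge x_2\},\qquad b_1\sigma=\sigma\cap\{x_2\ge x_1\}.$$
Since $W$ is transitive on unordered pairs of coordinates, the bisections of $\gamma\sigma$ are exactly the pairs $\gamma pb_0\sigma$, $\gamma pb_1\sigma$ with $p\in W$.

Part (i) below is the easy, cone-by-cone case of a result of De Concini and Procesi \cite{DP}.

\begin{lemma}\label{bisectlem}
(i) Given finitely many integral linear forms, any tile can be divided by iterated bisection into tiles on which none of the forms changes sign.

(ii) Every non-empty region is isomorphic to $\sigma$.
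\end{lemma}
\begin{proof}
(i) It suffices to treat one form $f$. Assume that $f$ changes sign, and bisect at generators $u_i$ and $u_k$ on which $f$ is maximal and minimal, respectively. Then $f(u_k)<f(u_i+u_k)<f(u_i)$. Consider the pair formed by $\max_lf(u_l)-\min_lf(u_l)$ and the number of generators at which one of the two extrema is attained. It drops lexicographically in both new tiles, so the process stops.

(ii) Apply (i) to the orthants of each sheet and to forms defining the region. This shows that the region is a finite disjoint union of tiles. The matrices $b_0,b_1$ give an isomorphism between two disjoint copies of $\sigma$ and $\sigma$.
\end{proof}

\subsection{Markings}

\subsubsection{Moves}
A {\em marking} of a region $Y$ is a finite set of embeddings $\sigma\to Y$ whose images partition $Y$. We consider the following moves and their inverses:
\begin{itemize}
\item[(M1)] replace a member $e$ by the two members $eb_0$ and $eb_1$;
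\item[(M2)] replace a member $e$ by $ep$, where $p\in W$.
\end{itemize}
Members of a marking need not be linear. Hence any ordered pair of distinct members has the form $(eb_0,eb_1)$ for a unique embedding $e$, and can be {\em merged} by the inverse of (M1).

\subsubsection{Weak factorization}
We will use the theorem of Morelli and W{\l}odarczyk: two smooth fans with the same support are connected by a sequence of smooth star subdivisions and their inverses, see \cite{Mor,Wlo,AMR}. A smooth star subdivision inserts the sum of the generators of a cone.

\begin{lemma}\label{markinglem}
Any two markings of a region are connected by moves.
\end{lemma}
\begin{proof}
By Lemma~\ref{bisectlem}(i), moves turn any marking into one whose members are linear. Such a marking is determined up to (M2) by a dissection of the region into tiles, and bisections of tiles are realized by moves. So we have to connect any two dissections into tiles by bisections and their inverses.

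First, the star subdivision of a tile at $u_1+\dots+u_j$ is achieved in this way. We use induction on $j$, the case $j=2$ being a bisection. Set $u'=u_1+\dots+u_{j-1}$. Subdivide the tile at $u'+u_j$, and then subdivide at $u'$ the unique new tile having $u_1,\dots,u_{j-1}$ among its generators. The same dissection is obtained by subdividing the original tile at $u'$ and then bisecting each new tile at $u'$ and $u_j$. This gives the induction step.

Given two dissections, choose in each relevant sheet a complete smooth fan such that every tile of either dissection is the support of a subfan. Applying weak factorization to each tile separately, we connect both dissections to the one given by these fans.
\end{proof}

\subsection{Simplicity}

\subsubsection{Transpositions}
A {\em transposition} is an automorphism that exchanges two disjoint non-empty regions by an isomorphism and its inverse, and is the identity elsewhere. Partitioning one of the two regions expresses it as a product of transpositions with smaller supports.

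\begin{proposition}\label{simpleprop}
(i) For a non-empty region $Y$, the group $\Aut(Y)$ is generated by transpositions and is simple.

(ii) If $Y_1\cap Y_2\ne\emptyset$, then $\Aut(Y_1)$ and $\Aut(Y_2)$ generate $\Aut(Y_1\cup Y_2)$.
\end{proposition}
\begin{proof}
(i) We can assume that $Y=\sigma$. Let $T$ be the normal subgroup generated by transpositions. Thompson's group $V$ acts on $\sigma$ by exchanging prefixes of words in $b_0,b_1$. It is simple \cite[\S6]{CFP}, hence generated by its transpositions, so its image lies in $T$. Also $W\subseteq T$. Indeed, the exchange of two coordinates is a transposition, and a cyclic permutation of three coordinates permutes three regions freely, so it is a product of two transpositions.

Merge the members of a marking until a single element $g\in\Aut(\sigma)$ remains. Another way of merging multiplies $g$ on the right by an element of the image of $V$. Hence the marking has a well defined class in $\Aut(\sigma)/T$, which is preserved by (M1). A move (M2) multiplies $g$ on the left by $epe^{-1}\in\Aut(e\sigma)$, and this element lies in $T$. By Lemma~\ref{markinglem} all markings have the same class. The marking $\{g\}$ has class $gT$, so $T=\Aut(\sigma)$.

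Now let $g\ne 1$ lie in a normal subgroup $N$. There is a non-empty region $A$ with $A\cap gA=\emptyset$ and $A\cup gA\ne\sigma$. If $\tau\in\Aut(A)$ is a transposition, then $g\tau g^{-1}\tau\in N$ is a transposition whose support is not all of $\sigma$. Such transpositions are conjugate to each other by Lemma~\ref{bisectlem}(ii), and they generate $T$. So $N=\Aut(\sigma)$.

(ii) By (i), it suffices to treat a transposition of two regions $A$ and $A'$. After subdividing we can assume that each of them lies in $Y_1$ or in $Y_2$, and that some non-empty region $A''\subseteq Y_1\cap Y_2$ is disjoint from both. Only the case $A\subseteq Y_1$, $A'\subseteq Y_2$ needs an argument. Conjugation by a transposition of $A$ and $A''$, which lies in $\Aut(Y_1)$, takes the given transposition into $\Aut(Y_2)$.
\end{proof}

\section{The module of piecewise constant functions}

Let $\Lambda=\ZZ[\Emb(\sigma,\sigma)]$ be the monoid ring. For a region $Y$, let $C(Y)$ be the group of functions $Y\to\ZZ$ that are constant on the parts of a finite partition into regions. Push-forward and extension by zero make $C=C(\sigma)$ a left $\Lambda$-module. In this section we prove that $C$ is of finite type.

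\subsection{Sequences of lattice vectors}

\subsubsection{The complex $D$}
Let $\cK$ be the poset of non-zero pointed cones in $\RR^n$. For $U\in\cK$, let $D_p(U)$ be the free abelian group on the sequences $v=(v_0,\dots,v_p)$ of non-zero lattice vectors in $U$, with the usual simplicial differential. Then $D(U)$ is a resolution of $\ZZ$. We set $D(0)=0$.

Let $|v|$ denote the cone generated by $v$. As a functor on $\cK$, the group $D_p$ is the sum of the representable functors attached to the cones $|v|\in\cK$. So for a contravariant functor $B$ on $\cK$ we have $B\otimes_\cK D_p=\bigoplus_vB(|v|)$.

\subsubsection{Sheafification}
We call $B$ {\em solid} if it vanishes on the cones that are not solid. For such $B$ set
$$\Sh(B)=\varinjlim_{\pi}\bigoplus_{U\in\pi}B(U),$$
where $\pi$ runs through the dissections of $\RR^n$ into solid pointed cones, ordered by refinement. These form a directed set, so $\Sh$ is exact and commutes with direct sums. Let $o$ denote $\ZZ$ with $\Gamma$ acting by the determinant.

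\begin{lemma}\label{sharblylem}
If $B$ is solid, then the homology of $B\otimes_\cK D$ is concentrated in degree $n-1$, where it equals $o\otimes\Sh(B)$. This identification is natural in $B$ and compatible with the action of $\Gamma$ on $\cK$.
\end{lemma}
\begin{proof}
For a solid $U\in\cK$, let $B_U$ be the functor equal to $\ZZ$ on the solid subcones of $U$ and to zero elsewhere. These are projective generators of the category of solid functors. Both $B\mapsto B\otimes_\cK D$ and $\Sh$ are exact and commute with sums, so it suffices to treat the functors $B_U$, naturally in $U$. We have $\Sh(B_U)=C(U)$ and
$$B_U\otimes_\cK D=D(U)\Big/\sum_HD(U\cap H),$$
where $H$ runs through the rational hyperplanes.

Let $\overline U$ be a cross-section of $U$. A sequence of vectors in $U$ defines an affine singular simplex in $\overline U$. For rational subspaces $L_1,\dots,L_r$, we claim that the resulting map
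$$\sum_iD(U\cap L_i)\to\Sing\Big(\overline U\cap\bigcup_iL_i\Big)$$
to the singular chain complex is a quasi-isomorphism. If $r=1$, then both sides resolve $\ZZ$ or both vanish. The general case follows by induction from the Mayer--Vietoris sequences.

Thus the homology in question is the colimit of the groups $H_*(\overline U,\overline U\cap\bigcup_iH_i)$ over finite rational arrangements $\{H_i\}$. Once the arrangement includes the hyperplanes of all facets of $U$, this homology lives in degree $n-1$ and is freely generated by the oriented chambers in $U$. The colimit is $o\otimes C(U)$. The class of $v=(v_0,\dots,v_{n-1})$ is the indicator function of $|v|$ times the sign of $\det(v)$, which shows naturality.
\end{proof}

\subsubsection{The functor $\TT$}\label{Tsec}
Let $\cC$ be the category with the same objects as $\cK$, in which a morphism $U\to U'$ is an element $\gamma\in\Gamma$ with $\gamma U\subseteq U'$. So a functor on $\cC$ is a $\Gamma$-equivariant functor on $\cK$. From now on, $B$ denotes the solid contravariant functor on $\cC$ given on solid cones by
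$$B(U)=\ZZ[\Emb(U,\sigma)].$$
By Lemma~\ref{bisectlem}(ii), each such $B(U)$ is a free $\Lambda$-module of rank one. For a complex $F$ of functors from $\cC$ to abelian groups, we define a complex of $\Lambda$-modules
$$\TT(F)=(o\otimes B)\otimes^{\mathbf L}_\cC F=o\otimes^{\mathbf L}_{\ZZ\Gamma}\big(B\otimes^{\mathbf L}_\cK F\big).$$

Assume that $F\subseteq D$ is a subcomplex spanned by a $\Gamma$-invariant set of sequences. Then the terms of $F$ are projective over $\cK$. Only sequences spanning $\RR^n$ contribute to $B\otimes_\cK F$, and $\Gamma$ permutes them freely. Hence neither tensor product has to be derived. In degree $p$, the complex $\TT(F)$ is the free $\Lambda$-module with one generator for each $\Gamma$-orbit of spanning sequences $(v_0,\dots,v_p)$ in $F$.

\begin{lemma}\label{Tlem}
For the constant functor $\ZZ$, the homology of $\TT(\ZZ)$ is the module $C$ placed in degree $n-1$.
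\end{lemma}
\begin{proof}
Every embedding becomes linear on the cones of a fine enough dissection. So $\Sh(B)$ does not change when $B$ is replaced by the subfunctor spanned by the linear embeddings, and
$$\Sh(B)=\bigoplus_{\gamma\in\Gamma}C(\gamma^{-1}\sigma).$$
The group $\Gamma$ permutes the summands simply transitively. Therefore $\Sh(B)$ has no higher $\Gamma$-homology, and the $\Lambda$-linear map sending $e\in\Emb(U,\sigma)$ to $1_{e(U)}$ identifies its coinvariants with $C$. Since $\TT(\ZZ)\simeq\TT(D)$, the claim follows from Lemma~\ref{sharblylem}.
\end{proof}

\subsection{Short vectors}

\subsubsection{Short sets}
For a positive definite quadratic form $q$ on $\RR^n$, let $m(q)$ be its minimum on $\ZZ^n\smallsetminus\{0\}$, and set
$$N(q)=\{v\in\ZZ^n\smallsetminus\{0\}\mid q(v)<2m(q)\}.$$
We call a set of vectors {\em short} if it is contained in $N(q)$ for some $q$. For $U\in\cK$, the short subsets of $U$ form a simplicial complex $\cN(U)$. Its ordered chain complex is a subcomplex $D^s(U)\subseteq D(U)$.

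\begin{lemma}\label{shortlem}
There are finitely many $\Gamma$-orbits of short sets spanning $\RR^n$. Hence $\TT(D^s)$ is of finite type.
\end{lemma}
\begin{proof}
Assume that $N(q)$ spans $\RR^n$, and normalize $q$ by $m(q)=1$. Hadamard's inequality gives $\det(q)\le 2^n$. By Mahler's compactness theorem, $q$ lies in a fixed compact set of positive definite forms after applying an element of $\Gamma$. The vectors with $q(v)<2$ then belong to a fixed finite set. The second claim follows from \S\ref{Tsec}.
\end{proof}

\subsubsection{Forms that nearly degenerate along a ray}
By Minkowski's theorem there is $\kappa>0$ such that $\det(q)\le\kappa$ implies $m(q)\le 1$. For $U\in\cK$, let $E(U)$ be the space of triples $(\xi,a,\ell)$, where $\xi$ is a real ray in $U$, $a$ is a positive semidefinite quadratic form with kernel $\RR\xi$, and $\ell$ is a real linear form which is positive on $\xi$, subject to two conditions:
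\begin{itemize}
\item[(a)] $a(v)\ge 2$ for every lattice vector $v$ outside $U\cup(-U)$;
\item[(b)] the positive definite form $q=a+\ell^2$ satisfies $\det(q)\le\kappa$.
\end{itemize}
The definition is $\Gamma$-equivariant, and $U\subseteq U'$ implies $E(U)\subseteq E(U')$. So $E$ is a functor on $\cC$.

\begin{lemma}\label{contractlem}
The space $E(U)$ is contractible.
\end{lemma}
\begin{proof}
Use the standard Euclidean structure and represent $\xi$ by a unit vector. Then $\det(q)=\ell(\xi)^2\det(a|_{\xi^\perp})$. For fixed $(\xi,a)$ the admissible $\ell$ form a convex set, and this set contains $(\kappa/\det(a|_{\xi^\perp}))^{1/2}\langle\xi,\cdot\rangle$, which depends continuously on $(\xi,a)$. So $E(U)$ is homotopy equivalent to the space of pairs $(\xi,a)$ satisfying (a).

For fixed $\xi$, the forms $a$ satisfying (a) again form a convex set. Since the space of rays in $U$ is contractible, it remains to choose such a form continuously in $\xi$. Write $U=\{f_1\ge 0,\dots,f_r\ge 0\}$ with integral linear forms $f_i$, and let $c=\max_i\|f_i\|$. We claim that $a(v)=2c^2\operatorname{dist}(v,\RR\xi)^2$ works.

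Assume that a lattice vector $v$ satisfies $a(v)<2$. After changing its sign we can write $v=t\xi+w$ with $t\ge 0$ and $\|w\|<1/c$. Then $f_i(v)\ge f_i(w)>-1$. Since $f_i(v)$ is an integer, $f_i(v)\ge 0$ for all $i$, and so $v\in U$.
\end{proof}

\begin{theorem}\label{Cth}
The $\Lambda$-module $C$ is of finite type.
\end{theorem}
\begin{proof}
Let $(\xi,a,\ell)\in E(U)$ and $q=a+\ell^2$. Every $v\in N(q)$ satisfies $a(v)\le q(v)<2$ by (b), hence $N(q)\subset U\cup(-U)$ by (a). Thus $N(q)\cap U$ is non-empty, and it does not change when $U$ is replaced by a larger pointed cone.

Send the triple to the point of $|\cN(U)|$ whose barycentric coordinates are proportional to the numbers $2m(q)-q(v)$ for $v\in N(q)\cap U$. Locally on $E(U)$ only finitely many $v$ occur, so this defines a continuous map $E(U)\to|\cN(U)|$. It is natural for the morphisms of $\cC$. We obtain maps of complexes of functors on $\cC$
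$$\Sing(E)\longrightarrow\Sing(|\cN|)\longleftarrow D^s,$$
compatible with the augmentations to $\ZZ$. The right-hand map is a quasi-isomorphism, and so is $\Sing(E)\to\ZZ$ by Lemma~\ref{contractlem}. Hence $\ZZ$ is a retract of $D^s$ in the derived category, and $\TT(\ZZ)$ is a retract of $\TT(D^s)$. Now apply Lemmas~\ref{Tlem} and~\ref{shortlem}, together with (F1).
\end{proof}

\section{Dissection algebras}

\subsection{Basic facts}

\subsubsection{The definition}
Let $A$ be a set of {\em labels}, graded by non-negative integers, with exactly one label $x$ of degree zero. A {\em monomial} on a region $Y$ is an expression
$$\mu=[a_1,e_1]\cdots[a_r,e_r],$$
where $a_i\in A$ and $e_1,\dots,e_r$ are the members of a marking of $Y$. Its degree is $\sum_i\deg(a_i)$, and we denote by $\pi(\mu)$ the partition of $Y$ into the regions $e_i\sigma$.

Let $R(Y)$ be the abelian group generated by the monomials, subject to the Koszul sign rule for reordering factors. The factors of a monomial are distinct, so $R(Y)$ is free on the monomials taken up to reordering. In particular, $R(\emptyset)=\ZZ$. Isomorphisms of regions act on these groups. For disjoint regions, juxtaposition gives products $R(Y_1)\otimes R(Y_2)\to R(Y_1\sqcup Y_2)$. The {\em augmentation} $\varepsilon\colon R(Y)\to\ZZ$ sends monomials of degree zero to $1$ and all others to $0$.

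Assume that for each label $a$ we are given an element $da\in R(\sigma)$ of degree $\deg(a)-1$. Set $d[a,e]=e_*(da)\in R(e\sigma)$ and extend $d$ by the Leibniz rule. If $d^2=0$ and $\varepsilon d=0$, we call $R$ a {\em dissection algebra}. We say that $R$ is {\em acyclic} if $\varepsilon\colon R(\sigma)\to\ZZ$ is a quasi-isomorphism. The same then holds for every region, including the empty one.

Given cycles $z_i\in R(\sigma)$ of degree $k\ge 1$, one can {\em adjoin} labels $a_i$ of degree $k+1$ with $da_i=z_i$. The result is a dissection algebra that agrees with $R$ in degrees at most $k$.

\subsubsection{The initial algebra}\label{initialsec}
Let $R^{(1)}$ have the label $x$, together with labels $t$ and $s_p$ $(p\in W)$ of degree one, where
$$dt=[x,b_0][x,b_1]-[x,\mathrm{id}],\qquad ds_p=[x,p]-[x,\mathrm{id}].$$
By Lemma~\ref{markinglem}, $H_0(R^{(1)}(Y))=\ZZ$ for every $Y$.

If $R$ is any dissection algebra with this property, then $H_k(R(\sigma))$ is a $\Lambda$-module. Namely, an embedding $e$ sends the class of a cycle $z$ to the class of $e_*(z)\nu$, where $\nu$ is any monomial of degree zero on $\sigma\smallsetminus e\sigma$. Two choices of $\nu$ differ by a boundary, so the class is well defined.

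\subsection{Linearization}

\subsubsection{Monomials with a distinguished factor}
Let $\Omega\subseteq R(\sigma)\otimes C$ be spanned by the elements $\mu\otimes f$, where $\mu$ is a monomial and $f$ is constant on the parts of $\pi(\mu)$. The partitions of the monomials occurring in $d\mu$ refine $\pi(\mu)$, so $\Omega$ is a subcomplex. For $\nu\in R(\sigma\smallsetminus e\sigma)$ write $[a,e]^\bullet\nu=[a,e]\nu\otimes 1_{e\sigma}$. Then
$$\Omega=\bigoplus_{a\in A}\ \bigoplus_{e\in\Emb(\sigma,\sigma)}[a,e]^\bullet R(\sigma\smallsetminus e\sigma)$$
as a graded group.

\subsubsection{The linear part}
Let $Q=Q(R)$ be the free graded $\Lambda$-module with basis $\langle a\rangle$ for $a\in A$. Define a surjection $\lambda\colon\Omega\to Q$ and a $\Lambda$-linear map $d\colon Q\to Q$ by
$$\lambda([a,e]^\bullet\nu)=\varepsilon(\nu)\,e\langle a\rangle,\qquad d\langle a\rangle=\lambda(da\otimes 1_\sigma).$$
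In $\Omega$ we have
\begin{equation}\label{deq}
d([a,e]^\bullet\nu)=e_*(da)\nu\otimes 1_{e\sigma}\pm[a,e]^\bullet d\nu.
\end{equation}
The map $\lambda$ sends the first term to $\varepsilon(\nu)\,e\,d\langle a\rangle$ and the second one to zero. So $\lambda d=d\lambda$, and in particular $Q$ is a complex.

\begin{proposition}\label{linearprop}
If $R$ is acyclic, then $Q(R)$ is a free resolution of $C$, with augmentation $\langle x\rangle\mapsto 1_\sigma$.
\end{proposition}
\begin{proof}
The composition of $\lambda$ with this augmentation is $\varepsilon\otimes\mathrm{id}\colon\Omega\to C$. We will show that both $\lambda$ and $\varepsilon\otimes\mathrm{id}$ are quasi-isomorphisms.

Filter $\Omega$ by the degree of the distinguished label, and filter $Q$ by degree. These filtrations are finite in each degree. The first term of \eqref{deq} lowers the filtration, because every label occurring in $da$ has degree less than $\deg(a)$. So the associated graded map of $\lambda$ is a direct sum of shifts of the maps $\varepsilon\colon R(\sigma\smallsetminus e\sigma)\to\ZZ$. Hence $\lambda$ is a quasi-isomorphism.

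Next, let $\Pi$ be the poset of finite partitions of $\sigma$ into non-empty regions, where $\pi\le\pi'$ means that $\pi'$ refines $\pi$. Let $R_\pi\subseteq R(\sigma)$ be spanned by the monomials with $\pi\le\pi(\mu)$. Then $R_\pi=\bigotimes_{Y\in\pi}R(Y)$, which resolves $\ZZ$ by the K\"unneth formula. In each degree, the contravariant functor $\pi\mapsto R_\pi$ is the sum of the representable functors attached to the partitions $\pi(\mu)$. So it is a projective resolution of the constant functor on $\Pi$.

Let $\Phi(\pi)\subset C$ consist of the functions that are constant on the parts of $\pi$. The tensor product over $\Pi$ of the above resolution with $\Phi$ is $\bigoplus_\mu\mu\otimes\Phi(\pi(\mu))=\Omega$. Thus $\Omega$ computes the derived colimit of $\Phi$. Since $\Pi$ is directed, this is $\varinjlim\Phi=C$, placed in degree zero.
\end{proof}

\subsection{Finiteness}

\subsubsection{Finitely many labels in each degree}
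We can now transfer Theorem~\ref{Cth} from the linear part to the algebra.

\begin{proposition}\label{Tateprop}
One can obtain an acyclic dissection algebra from $R^{(1)}$ by adjoining finitely many labels in each degree $k\ge 2$.
\end{proposition}
\begin{proof}
Let $k\ge 1$. Assume that $R$ extends $R^{(1)}$, has finitely many labels, all of degree at most $k$, and satisfies $H_j(R(\sigma))=0$ for $0<j<k$. It suffices to prove that the $\Lambda$-module $H=H_k(R(\sigma))$ is finitely generated. Indeed, adjoining a label $a$ with $da=z$ for each generator $[z]$ then kills $H$, because $d([a,e]\nu)=e_*(z)\nu$ when $\nu$ has degree zero.

Enlarge $R$ to an acyclic algebra $R'$ by adjoining arbitrarily many labels in degrees $k+1,k+2,\dots$, and set $Q'=Q(R')$. By Proposition~\ref{linearprop}, $Q'$ is a free resolution of $C$, and it is finitely generated in degrees at most $k$. So the module
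$$M=\operatorname{Coker}(Q'_{k+2}\to Q'_{k+1})\cong\operatorname{Ker}(Q'_k\to Q'_{k-1})$$
is finitely generated by Theorem~\ref{Cth} and (F3). We will show that $H$ is a quotient of $M$.

If $\deg(a)=k+1$, then $da$ is a cycle in $R(\sigma)$. Define a $\Lambda$-linear map $\phi\colon Q'_{k+1}\to H$ by sending $\langle a\rangle$ to the class of $da$. Every element of $R'(\sigma)$ of degree $k+1$ has the form
$$y=y_0+\sum_ic_i[a_i,e_i]\nu_i,$$
where $y_0\in R(\sigma)$, $c_i\in\ZZ$, $\deg(a_i)=k+1$, and the $\nu_i$ are monomials of degree zero. Since $R$ has no labels of degree $k+1$, we have $\lambda(y_0\otimes 1_\sigma)=0$. Hence $\lambda(y\otimes 1_\sigma)=\sum_ic_ie_i\langle a_i\rangle$, and
$$\phi(\lambda(y\otimes 1_\sigma))=[dy]\in H.$$
Every $k$-cycle of $R(\sigma)$ has the form $dy$ because $R'$ is acyclic, so $\phi$ is surjective. Taking $y=db$ for a label $b$ of degree $k+2$, we get $\phi(d\langle b\rangle)=0$. Thus $\phi$ factors through $M$.
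\end{proof}

\subsubsection{Matching complexes}
A monomial of given degree can contain the label $x$ arbitrarily many times. We deal with this by the descending link argument that is used for Thompson's group $V$, see \cite{Br87,Far}. Let $M_w$ be the simplicial complex whose vertices are the ordered pairs of distinct elements of $\{1,\dots,w\}$, and whose simplices are the sets of pairwise disjoint pairs. The following bound is well known.

\begin{lemma}\label{matchlem}
If $i\ge -1$ and $w\ge 3i+5$, then $\widetilde H_i(M_w)=0$.
\end{lemma}
\begin{proof}
For $i=-1$ this says that $M_w$ is non-empty. For $i\ge 0$, start with the star of the vertex $(1,2)$, which is contractible. Add the vertices that involve $1$ but not $2$, and then the remaining vertices, all of which involve $2$. Within each of the two families no two vertices are adjacent. A vertex of the first family is attached along a copy of $M_{w-3}$, and a vertex of the second one along a copy of $M_{w-2}$. The claim follows by induction on $i$.
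\end{proof}

\begin{theorem}\label{FPth}
The group $V(\Gamma)$ is of type $\FP_\infty$. In particular, it is finitely generated, and so are its integral homology groups.
\end{theorem}
\begin{proof}
Set $G=\Aut(\sigma)\cong V(\Gamma)$ and let $R$ be as in Proposition~\ref{Tateprop}. Then $R(\sigma)$ is a resolution of $\ZZ$ by $\ZZ G$-modules, and we should show that it is of finite type.

The group $G$ acts simply transitively on the ordered markings of $\sigma$ of a given length. So the monomials with a given multiset of labels span a module induced from a character of a finite subgroup. Such a module is of finite type.

For a monomial, let $p$ be the total degree of its factors with labels other than $x$ and $t$. Let $w$ be the number of factors labelled $x$ plus twice the number of factors labelled $t$. The differential does not increase $p$, so $p$ defines a filtration $F_p$ of $R(\sigma)$. On $F_p/F_{p-1}$ the differential acts only on the factors labelled $t$, and it does not increase $w$. Let $E_{p,w}$ be the graded pieces of the resulting filtration of $F_p/F_{p-1}$. Only finitely many multisets of labels occur in $E_{p,w}$, so it is of finite type.

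In $E_{p,w}$ the differential is given by $d[t,e]=[x,eb_0][x,eb_1]$. Making this substitution in all factors labelled $t$ turns a monomial into a monomial $\mu$ with $w$ factors labelled $x$ and none labelled $t$. The monomials that give a fixed $\mu$ correspond to the sets of disjoint ordered pairs among those $w$ factors. They span a copy of the augmented oriented chain complex of $M_w$, with the empty simplex in degree $p$. By Lemma~\ref{matchlem},
$$H_{p+j}(E_{p,w})=0\quad\text{whenever } j<0 \text{ or } w\ge 3j+2.$$
It follows from (F1) and (F2) that each $F_p/F_{p-1}$ is of finite type. Since $R(\sigma)/F_p$ lives in degrees greater than $p$, the same two facts show that $R(\sigma)$ is of finite type.
\end{proof}

\section{Finite presentation}

In this section $Y=\RR^n\sqcup Z$, where $Z$ is a second copy of $\RR^n$, and $G=\Aut(Y)\cong V(\Gamma)$. We view $\Gamma$ as a subgroup of $\Aut(\RR^n)\subset G$. By Theorem~\ref{FPth}, the automorphism group of every region is finitely generated.

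\subsection{A relative presentation}

\subsubsection{The complex of embeddings}
For a non-empty region $Y'$, let $X(Y')$ be the simplicial complex whose simplices are the finite sets of embeddings $Z\to Y'$ with pairwise disjoint images that do not cover $Y'$. Complexes of this kind are used in \cite{SW,KLMMS}.

\begin{lemma}\label{simplyconnlem}
The complex $X(Y')$ is simply connected.
\end{lemma}
\begin{proof}
Given vertices $e$ and $e'$, choose disjoint non-empty regions $Y_1\subsetneq Y'\smallsetminus e(Z)$ and $Y_2\subsetneq Y'\smallsetminus e'(Z)$ that do not cover $Y'$. Embeddings onto $Y_1$ and $Y_2$ give a path from $e$ to $e'$. So the complex is connected, and so is the link $X(Y'\smallsetminus e(Z))$ of any vertex $e$.

Let an edge loop pass through $e$, and let $e'$ be a vertex with $e'(Z)\subseteq e(Z)$. The two neighbors of $e$ on the loop are joined by a path in the link of $e$, and this link is contained in the link of $e'$. Hence replacing $e$ by $e'$ does not change the free homotopy class of the loop. In this way we can shrink all vertices until their images together do not cover $Y'$. The loop then lies in the link of a vertex.
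\end{proof}

\begin{corollary}\label{relativecor}
The inclusion of $\Aut(\RR^n)$ in $G$ extends to a surjection $\Aut(\RR^n)*F\to G$, where $F$ is a free group of finite rank, whose kernel is normally generated by finitely many elements.
\end{corollary}
\begin{proof}
By \cite{Br84}, such a presentation over a vertex stabilizer exists whenever a group acts on a simply connected complex with one orbit of vertices, finitely many orbits of edges and triangles, and finitely generated edge stabilizers. By Lemma~\ref{bisectlem}(ii), $G$ is transitive on the simplices of $X(Y)$ of each dimension. The stabilizer of the inclusion $Z\to Y$ is $\Aut(\RR^n)$. The stabilizer of an edge contains the automorphism group of a region with index two.
\end{proof}

\subsection{A finitely presented central extension}

\subsubsection{Notation}
For a primitive integral linear form $f$, let $G_f$ be the automorphism group of the half-space $\{f\le 0\}\subset\RR^n$. Let $\sigma_*$ be the copy of $\sigma$ in $Z$, and let $\tau$ be the transposition that exchanges $\sigma$ and $\sigma_*$ and preserves coordinates. Set $\tau_\gamma=\gamma\tau\gamma^{-1}$ for $\gamma\in\Gamma$.

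Fix a surjection from a free group of finite rank onto $G$. In this free group choose a lift $\ttau$ of $\tau$, and lifts of finite generating sets of $\Gamma$, $G_{x_1}$ and $\Aut(Z)$. Also choose a finite set $S$, closed under inversion, whose image generates $\Aut(\RR^n)$. For each $h\in S$, fix a dissection of $\RR^n$ into tiles $\delta$ on which the image of $h$ acts by elements $\gamma_{h,\delta}\in\Gamma$.

Let $\tG$ be the quotient of the free group by finitely many relations that hold in $G$. Let $\tG_{x_1}$ and $\tG_Z$ be the subgroups of $\tG$ generated by the chosen lifts for $G_{x_1}$ and $\Aut(Z)$.

\begin{lemma}\label{rellem}
One can choose $\tG$ so that the following conditions hold.
\begin{itemize}
\item[(1)] The chosen lifts define a homomorphism $\Gamma\to\tG$, by which we view $\Gamma$ as a subgroup of $\tG$.
\item[(2)] The stabilizer of $x_1$ in $\Gamma$ normalizes $\tG_{x_1}$. So the groups $\tG_f=\gamma\tG_{x_1}\gamma^{-1}$, where $f=x_1\circ\gamma^{-1}$, are well defined for all primitive $f$.
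\item[(3)] $\tG_{x_1+x_2}\subseteq\langle\tG_{x_1},\tG_{x_2}\rangle$.
\item[(4)] $\ttau$ commutes with $\tG_{x_1},\dots,\tG_{x_n}$.
\item[(5)] If $h\in S$ and $\delta=\{f_1\ge 0,\dots,f_n\ge 0\}$ is one of its tiles, with $f_i$ primitive, then $\gamma_{h,\delta}^{-1}h\in\langle\tG_{f_1},\dots,\tG_{f_n}\rangle$.
\item[(6)] $\tG_Z$ commutes with $\Gamma$ and with $S$.
\item[(7)] For each $p\in W$ we have $\ttau\in\langle\tG_Z,\ttau_{pb_0},\ttau_{pb_1}\rangle$, where $\ttau_\gamma=\gamma\ttau\gamma^{-1}$.
\item[(8)] $\tG$ is generated by $\tG_Z$ and the elements $\ttau_\gamma$.
\item[(9)] $\tG$ is generated by $S$ and fixed lifts of the generators of $F$ from Corollary~\ref{relativecor}. The finitely many relators of that corollary, written as words in these elements, are trivial in $\tG$.
\end{itemize}
\end{lemma}
\begin{proof}
The group $\Gamma$ is finitely presented, and the stabilizer of $x_1$ is finitely generated. So each condition amounts to finitely many relations, once we know that its analogue holds in $G$. Each condition also persists when more relations are added. In $G$, conditions (1), (2), (4), (6) and (9) are clear.

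Conditions (3) and (5) follow from Proposition~\ref{simpleprop}(ii). For (3), note that $\{x_1+x_2\le 0\}$ is covered by the overlapping half-spaces $\{x_1\le 0\}$ and $\{x_2\le 0\}$. For (5), note that $\gamma_{h,\delta}^{-1}h$ is the identity on $\delta$, and that $\RR^n\smallsetminus\delta$ is the union of the half-spaces $\{f_i\le 0\}$, which all contain $-\delta$.

For (7), choose $u_i\in\Aut(Z)$ that restricts to $pb_i$ on $\sigma_*$. This is possible by Lemma~\ref{bisectlem}(ii). Then $\tau$ is the product of the two transpositions $u_i\tau_{pb_i}u_i^{-1}$.

For (8), the group $\tau_\gamma\Aut(Z)\tau_\gamma$ is the automorphism group of $\gamma\sigma\sqcup(Z\smallsetminus\sigma_*)$. Let $\gamma\sigma$ run through the orthants and apply Proposition~\ref{simpleprop}(ii).
\end{proof}

\begin{proposition}\label{centralprop}
Let $\tG$ be as in Lemma~\ref{rellem}, and let $K$ be the kernel of the map $\langle S\rangle\to G$, where $\langle S\rangle\subseteq\tG$. Then $K$ is central in $\tG$.
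\end{proposition}
\begin{proof}
Step 1. {\it If a primitive form $f$ is non-negative on $\gamma\sigma$, then $\ttau_\gamma$ commutes with $\tG_f$.} By conjugation we can assume that $\gamma=1$. Write $f=\sum_ic_if_i$ with $c_i\ge 0$, where $f_1,\dots,f_n$ is a basis of the dual lattice such that $\ttau$ commutes with all $\tG_{f_i}$. By (4), we can start with $f_i=x_i$. If only one coefficient is positive, then $f$ is one of the $f_i$ and we are done.

Otherwise, $c_i\ge c_j>0$ for some $i\ne j$. The unordered pair $\{f_i,f_j\}$ is a $\Gamma$-translate of $\{x_1,x_2\}$, so $\ttau$ commutes with $\tG_{f_i+f_j}$ by (3). Replacing $f_j$ by $f_i+f_j$ keeps the coefficients non-negative and decreases their sum. We conclude by induction.

Step 2. {\it If $h\in S$ and $\gamma\sigma$ lies in a tile $\delta$ of $h$, then $h\ttau_\gamma h^{-1}=\ttau_{\gamma_{h,\delta}\gamma}$.} Indeed, the forms defining $\delta$ are non-negative on $\gamma\sigma$. So $\gamma_{h,\delta}^{-1}h$ commutes with $\ttau_\gamma$ by (5) and Step 1.

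Step 3. {\it An element $w\in K$ commutes with all $\ttau_\gamma$.} Write $w=h_r\cdots h_1$ with $h_i\in S$. Call a tile {\em good} if, for every $i$, the image of $h_{i-1}\cdots h_1$ in $G$ is linear on it and takes it into one of the tiles of $h_i$. There is a finite set of integral linear forms such that a tile is good whenever none of these forms changes sign on it.

If $\gamma\sigma$ is good, then Step 2 gives $w\ttau_\gamma w^{-1}=\ttau_{\gamma'\gamma}$, where $\gamma'\in\Gamma$ is the matrix by which $w$ acts on $\gamma\sigma$. Since $w$ is trivial in $G$, we have $\gamma'=1$. So $w$ commutes with $\ttau_\gamma$ in this case.

For an arbitrary $\gamma$, conditions (6) and (7) give
$$\ttau_\gamma\in\langle\tG_Z,\ttau_{\gamma pb_0},\ttau_{\gamma pb_1}\rangle\quad\text{for all }p\in W.$$
By (6), $w$ commutes with $\tG_Z$. So the claim for $\gamma\sigma$ follows from the claim for the two halves of any of its bisections. By Lemma~\ref{bisectlem}(i), iterated bisection leads to good tiles.

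The proposition now follows from Step 3, (6) and (8).
\end{proof}

\begin{theorem}\label{fpth}
The group $V(\Gamma)$ is finitely presented.
\end{theorem}
\begin{proof}
Since $K$ is central, we can form $\tG/K$, and this group contains $\langle S\rangle/K=\Aut(\RR^n)$. By (9) and Corollary~\ref{relativecor}, this inclusion extends to a surjection $G\to\tG/K$, which is a section of the projection $\tG/K\to G$. Hence $G=\tG/K$.

The five-term sequence of this central extension contains the exact sequence
$$H_2(G,\ZZ)\to K\to H_1(\tG,\ZZ).$$
The left term is finitely generated by Theorem~\ref{FPth}, and the right term is finitely generated because $\tG$ is. So $K$ is finitely generated. Since $\tG$ is finitely presented, so is $G$.
\end{proof}

This completes the proof of Theorem~\ref{mainth}.

\section{Geometric subgroups}\label{embsec}

\subsection{Proof of Corollary~\ref{embcor}}

\subsubsection{Spheres}
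View $S^{n-1}$ as the set of rays in $\RR^n$. A piecewise integral projective homeomorphism acts by a matrix in $\GL_n(\ZZ)$ on each cone of a finite rational fan, so it defines an element of $V_n$. By continuity, this element determines the homeomorphism. This proves (i).

\subsubsection{Surfaces}
Fix a pants decomposition of the closed orientable surface of genus $g\ge 3$. Dehn--Thurston coordinates identify the space of measured laminations with the cone $(\RR_{\ge 0}\times\RR)^{3g-3}$, up to identifications on its boundary. The multicurves correspond to the points of a lattice $L$ of finite index in $\ZZ^{6g-6}$. Each mapping class acts by a homeomorphism that permutes the multicurves and is linear on each cone of a finite rational dissection, see \cite{Pen,PH}.

On a solid cone, such a linear map and its inverse take points of $L$ to points of $L$, so the map belongs to $\GL(L)$. Choosing a basis of $L$ and applying Lemma~\ref{bisectlem}(ii), we obtain a homomorphism from the mapping class group to $V_{6g-6}$. For $g\ge 3$ the action on measured laminations is faithful, and it is continuous. So the homomorphism is injective, which proves (ii).

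\begin{thebibliography}{KLMMS}

\bibitem[AMR]{AMR} D. Abramovich, K. Matsuki and S. Rashid, {\em A note on the factorization theorem of toric birational maps after Morelli and its toroidal extension}, Tohoku Math. J. {\bf 51} (1999), 489--537.

\bibitem[AP]{AP} K. Adiprasito and I. Pak, {\em All triangulations have a common stellar subdivision}, arXiv:2404.05930.

\bibitem[Ash]{Ash} A. Ash, {\em Small-dimensional classifying spaces for arithmetic subgroups of general linear groups}, Duke Math. J. {\bf 51} (1984), 459--468.

\bibitem[BFHZ]{BFHZ} J. Belk, F. Fournier-Facio, J. Hyde and M. C. B. Zaremsky, {\em Boone--Higman embeddings of $\Aut(F_n)$}, arXiv:2503.21882.

\bibitem[Br82]{Br82} K. S. Brown, {\em Cohomology of groups}, Graduate Texts in Mathematics 87, Springer, 1982.

\bibitem[Br84]{Br84} K. S. Brown, {\em Presentations for groups acting on simply-connected complexes}, J. Pure Appl. Algebra {\bf 32} (1984), 1--10.

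\bibitem[Br87]{Br87} K. S. Brown, {\em Finiteness properties of groups}, J. Pure Appl. Algebra {\bf 44} (1987), 45--75.

\bibitem[CFP]{CFP} J. W. Cannon, W. J. Floyd and W. R. Parry, {\em Introductory notes on Richard Thompson's groups}, Enseign. Math. {\bf 42} (1996), 215--256.

\bibitem[DP]{DP} C. De Concini and C. Procesi, {\em Complete symmetric varieties II. Intersection theory}, Adv. Stud. Pure Math. {\bf 6} (1985), 481--513.

\bibitem[Dup]{Dup} J. L. Dupont, {\em Scissors congruences, group homology and characteristic classes}, World Scientific, 2001.

\bibitem[Far]{Far} D. S. Farley, {\em Finiteness and CAT(0) properties of diagram groups}, Topology {\bf 42} (2003), 1065--1082.

\bibitem[GKR]{GKR} S. Galatius, A. Kupers and O. Randal-Williams, {\em Cellular $E_k$-algebras}, arXiv:1805.07184.

\bibitem[KLMMS]{KLMMS} A. Kupers, E. Lemann, C. Malkiewich, J. Miller and R. J. Sroka, {\em Scissors automorphism groups and their homology}, arXiv:2408.08081.

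\bibitem[Lag]{Lag} J. C. Lagarias, {\em Geodesic multidimensional continued fractions}, Proc. London Math. Soc. {\bf 69} (1994), 464--488.

\bibitem[LS]{LS} R. Lee and R. H. Szczarba, {\em On the homology and cohomology of congruence subgroups}, Invent. Math. {\bf 33} (1976), 15--53.

\bibitem[Li]{Li} X. Li, {\em Ample groupoids, topological full groups, algebraic K-theory spectra and infinite loop spaces}, arXiv:2209.08087.

\bibitem[Lur]{Lur} J. Lurie, {\em Higher algebra}, 2017.

\bibitem[Mat]{Mat} H. Matui, {\em Topological full groups of one-sided shifts of finite type}, J. Reine Angew. Math. {\bf 705} (2015), 35--84.

\bibitem[Mil]{Mil} J. Milnor, {\em Introduction to algebraic K-theory}, Annals of Mathematics Studies 72, Princeton University Press, 1971.

\bibitem[Mor]{Mor} R. Morelli, {\em The birational geometry of toric varieties}, J. Algebraic Geom. {\bf 5} (1996), 751--782.

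\bibitem[Nek]{Nek} V. Nekrashevych, {\em Simple groups of dynamical origin}, Ergodic Theory Dynam. Systems {\bf 39} (2019), 707--732.

\bibitem[Pen]{Pen} R. C. Penner, {\em The action of the mapping class group on curves in surfaces}, Enseign. Math. {\bf 30} (1984), 39--55.

\bibitem[PH]{PH} R. C. Penner with J. L. Harer, {\em Combinatorics of train tracks}, Annals of Mathematics Studies 125, Princeton University Press, 1992.

\bibitem[Sta]{Stacks} The Stacks Project Authors, {\em The Stacks Project}.

\bibitem[Ste]{Ste} M. Stein, {\em Groups of piecewise linear homeomorphisms}, Trans. Amer. Math. Soc. {\bf 332} (1992), 477--514.

\bibitem[Tat]{Tate} J. Tate, {\em Homology of Noetherian rings and local rings}, Illinois J. Math. {\bf 1} (1957), 14--27.

\bibitem[TZ]{TZ} Y. Tschinkel and Z. Zhang, {\em Oda's conjecture in dimension 3}, arXiv:2612.15257.

\bibitem[W{\l}o]{Wlo} J. W{\l}odarczyk, {\em Decomposition of birational toric maps in blow-ups and blow-downs}, Trans. Amer. Math. Soc. {\bf 349} (1997), 373--411.

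\end{thebibliography}

\end{document}
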